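# Stable cusp formation and vorticity blow-up for the two-dimensional free-boundary Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional drop of viscous incompressible fluid with a stress-free surface can form a cusp in finite time, from smooth data and without external force. The curvature blows up like $(T-t)^{-2}$, and the vorticity and pressure like $(T-t)^{-1}$. No two boundary particles collide, so the singularity is not a splash. It occurs for an open set of data, with no symmetry assumption. It persists for the Oldroyd-B system at infinite Weissenberg number when the polymer stress is small and supported in the bulk.

## 1. Introduction

A viscous drop $\Omega(t)\subset\mathbb R^2=\mathbb C$, whose boundary moves with the fluid, obeys
$$\partial_tu+u\cdot\nabla u=\operatorname{div}\sigma+f,\quad \operatorname{div}u=0\ \text{ in }\Omega(t),\qquad \sigma n=0\ \text{ on }\partial\Omega(t).\tag{1}$$
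Here $\sigma=2Du-pI$ and $Du=\frac12(\nabla u+\nabla u^T)$. A *datum* is a smooth Jordan domain $\Omega_0$ together with a divergence-free $u_0\in C^\infty(\overline{\Omega}_0)$ whose tangential stress vanishes on $\partial\Omega_0$. Data carry the $C^\infty$ topology, through parametrizations by the closed unit disc.

**Previous results.** Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [4] and Coutand and Shkoller [5] proved that (1) can form a *splash*, in which two separate parts of the surface touch. Di Iorio, Marcati and Spirito [7, 8] extended this to Oldroyd-B fluids. See [18] for three-dimensional viscoelasticity and [10] for surface tension. In a splash the solution stays locally smooth and only embeddedness is lost. Another classical breakdown is the irrotational collapse of a radial cavity [17], in which a whole boundary component shrinks to a point.

Cusps on viscous free surfaces are observed experimentally [14, 15], but their theory concerns Stokes flow, without inertia. Howison and Richardson [13] found explicit Stokes flows, driven by a point sink, that form cusps in finite time. See [3] for recent local asymptotics. To my knowledge, no solution of (1) was known to break down other than by a collision of boundary particles.

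**Theorem 1.** *There is a nonempty open set of data for which the solution of (1) with $f=0$ has a finite lifespan $T$ and the following properties.*

1. *For $0<t<T$ the solution is smooth and $\partial\Omega(t)$ is a smooth Jordan curve. The velocity is uniformly bounded.*
2. *As $t\to T$,*
$$\max_{\partial\Omega(t)}|\text{curvature}|\asymp (T-t)^{-2},\qquad \|\operatorname{curl}u\|_{L^\infty}\asymp\|p\|_{L^\infty}\asymp (T-t)^{-1}.$$
3. *Distinct boundary particles have distinct limits as $t\to T$. The limit curve is a Jordan curve, regular and $C^2$ except at one point. There it has an inward semicubical cusp: $x\sim C_1\theta^2$, $y\sim C_2\theta^3$ in suitable coordinates, with $C_1,C_2>0$.*
4. *Magnified about the tip by a factor $\asymp(T-t)^{-2}$, the surface converges, up to rigid motions, to a parabola.*

*The open set can be chosen so that $\sup_{t<T}\|u\|_{L^\infty}$ is arbitrarily small.*

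The Oldroyd-B system at infinite Weissenberg number, studied in [7], is (1) with $f=0$ and with $\sigma$ replaced by $\sigma+\tau$, where
$$\partial_t\tau+u\cdot\nabla\tau=\nabla u\,\tau+\tau\nabla u^T.$$

**Theorem 2.** *Conclusions 1–4 hold for this system for a nonempty open set of data with $\{|z|\le 4/5\}\subset\Omega_0$, and for all symmetric $\tau_0$ that are supported in $\{|z|\le1/2\}$ and sufficiently small in $C^\infty$.*

As in the splash theorems, the initial domains are close to the singular one. Surface tension is absent. Theorem 2 does not cover stresses that are positive definite up to the surface, as assumed in [7]. That case is not perturbative: in a collapse of this type $n\cdot\tau n$ would grow like $(T-t)^{-2}$ and exceed the viscous stress.

**Outline.** We use a conformal map $w$ close to that of a cardioid, with an opening parameter $\varepsilon(t)\approx |w'(1,t)|$, and show that $\varepsilon$ reaches zero linearly. At parameter $\theta$ the notch has width $\asymp\theta(\varepsilon+\theta^2)$. To exclude an earlier splash we must therefore control the third-order expansion of $w$ at the tip, although $\int^T\|\nabla u\|_\infty dt=\infty$.

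We isolate the one non-integrable term in the boundary velocity and remove it with an integrating factor. This device is an approximate form of the conserved moments of Stokes flow [6]. Inertia is controlled by energy estimates for material derivatives, in the manner of Hoff [12]. A force is used only to prepare the datum.

## 2. Preliminaries

Throughout, $\delta=1/100$, $\mathbb D$ is the unit disc, and $\zeta=e^{i\theta}$ on $\mathbb T=\partial\mathbb D$.

### Local theory

We use the following standard facts. For each datum and smooth $f(z,t)$, problem (1) has a unique maximal solution on some $[0,T)$. It is smooth for $t>0$. On compact subintervals of $(0,T)$, the Lagrangian boundary curve and the Eulerian fields depend continuously on the datum in $C^\infty$. The solution continues as long as $u$ is bounded in $C^{2,\delta}$ and $\Omega(t)$ is the image of $\mathbb D$ under uniformly bi-Lipschitz maps bounded in $C^{2,\delta}$.

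Existence, uniqueness and maximal regularity of the linearization, for Lagrangian velocities in $L^6_tW^{2,6}\cap W^{1,6}_tL^6$, go back to Solonnikov; see [16, §§2–3]. The implicit function theorem then gives smooth dependence on parameters and a locally uniform existence time. Continuation follows by compactness.

For smoothness, use Angenent's parameter trick [2]. Dilate time, and relabel particles by the flows of smooth vector fields tangent to the boundary. All the resulting derivatives lie in the same space and depend continuously on the datum. Thus the boundary is smooth, and all material derivatives of $u$ lie in $W^{2,6}$ for $t>0$. Elliptic regularity for the Stokes problems (14) below gives the rest.

### Operators

Write $\partial=\partial_\zeta$. Let $P_+$ be the projection onto frequencies $\ge0$ on $\mathbb T$, with values identified with holomorphic functions, and let $P_-=1-P_+$. Let $\partial_\theta^{-1}F$ be the mean-zero primitive of $F$ minus its mean. Let $\mathcal B$ be the Bergman projection, and set
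$$\mathcal Cg(\zeta)=\frac1\pi\int_{\mathbb D}\frac{g(\xi)}{\zeta-\xi}\,dA(\xi),\qquad \overline{\mathcal C}g=\overline{\mathcal C\bar g}.$$

Classically (Cauchy–Pompeiu, Vekua, Privalov, M. Riesz):

- $\bar\partial\mathcal Cg=g$ and $F=P_+F+\mathcal C\bar\partial F$. The trace of $\mathcal Cg$ has only negative frequencies.
- $\mathcal C$ maps $C^{j,\delta}$ to $C^{j+1,\delta}$, and $L^s$ to $W^{1,s}$ for $1<s<\infty$.
- $P_+$ and $\mathcal B$ are bounded on $C^{j,\delta}$ and on $L^s$.

Pairing with monomials gives
$$\mathcal B\partial F=(P_+F)'.\tag{2}$$
For holomorphic $g$ put $\mathcal T_gF=P_+(\bar gF)$. Then $\mathcal T_g\mathcal T_h=\mathcal T_{gh}$.

### Spaces with extra regularity at one point

For $j,k\in\{0,1,2\}$ define, on $\overline{\mathbb D}$ or $\mathbb T$,
$$Z^j_k=C^{j+2,\delta}+(\zeta-1)^kC^{j,\delta},$$
normed by the infimum over decompositions. There are two equivalent descriptions.

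- By Taylor's formula, $F\in Z_k^j$ exactly when there is a polynomial $P(\zeta,\bar\zeta)$ of degree $\le j+k$ with the following property. For $0<s\le1$, the $C^{j,\delta}$ norm of $F-P$ on the annulus $\{s/2\le|\zeta-1|\le2s\}$, rescaled to unit size, is $O(s^{j+k+\delta})$. In particular, $Z^j_k$ is invariant under conjugation.
- On $\mathbb T$ the norm is equivalent to $\sum_{i\le k}\|\mathsf d^iF\|_{C^{j,\delta}}$, where $\mathsf dF=(F-F(1))/(\zeta-1)$.

For holomorphic functions the norms on $\mathbb T$ and $\overline{\mathbb D}$ are equivalent.

Let $\mu\in\mathbb C$ satisfy $\varepsilon:=\operatorname{Re}\mu\in(0,\frac1{10}]$ and $|\operatorname{Im}\mu|\le2\varepsilon$. Put
$$r=1-\mu,\quad\lambda=1-r\zeta,\quad\rho=\varepsilon+|\zeta-1|,\quad \|F\|_{j,\varepsilon}=\|F\|_{Z^j_1}+\varepsilon\|F\|_{Z^j_2}.$$
Then $1-|r|\asymp\varepsilon$, and $|\lambda|\asymp\rho$ on $\overline{\mathbb D}$.

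**Lemma 1.** *The following hold uniformly in $\mu$.*

(a) $\|FG\|_{j,\varepsilon}\lesssim\|F\|_{j,\varepsilon}\|G\|_{j,\varepsilon}$.

(b) *$\mathcal C$ and $\overline{\mathcal C}$ map $Z^j_k$ to $Z^{j+1}_k$ for $j=0,1$. On $\mathbb T$, the maps $P_+:Z^j_k\to Z_k^j$, $\partial_\theta:Z^2_k\to Z^1_k$, $\partial_\theta^{-1}:Z^1_k\to Z^2_k$ and $\mathsf d\partial_\theta^{-1}:Z^2_k\to Z^2_k$ are bounded.*

(c) *For holomorphic $F$ and $g$, smooth up to $\mathbb T$,*
$$\|\mathcal T_gF\|_{Z^2_k}\lesssim\|g\|_\infty\|F\|_{Z^2_k},\qquad \|\mathcal T_gF\|_{Z^2_k}\lesssim\|\rho g\|_\infty\big(\|F\|_{Z^2_k}+\|\mathsf dF\|_{Z^2_k}\big).$$

(d) *$\|(\zeta-\bar r)F\|_{Z^2_2}\lesssim\|F\|_{2,\varepsilon}$. The reverse inequality holds for holomorphic $F$.*

*Proof.* (a) Take nearly optimal decompositions $F=P+(\zeta-1)F_1$ and $G=\tilde P+(\zeta-1)G_1$ in $Z_1^j$. Then use
$$FG=PG+\tilde PF-P\tilde P+(\zeta-1)^2F_1G_1.$$

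(b) Both $\mathcal C$ and $P_+$ commute with multiplication by $\zeta-1$ up to a constant function. The claim for $\partial_\theta$ follows from Leibniz's rule and $g=g(1)+(\zeta-1)\mathsf dg$. For the last two maps, use near $\theta=0$
$$\int_0^\theta s^kg(s)\,ds=\theta^{k+1}g^\sharp(\theta),\qquad g^\sharp(\theta)=\int_0^1s^kg(s\theta)\,ds,\qquad(\theta g^\sharp)'=g-kg^\sharp.$$

(c) The first bound with $k=0$ goes back to Havin [11]. The operator $\mathcal T_g$ preserves quadratic polynomials. In Cauchy's formula for $(\mathcal T_gF)'''(\xi)$ we may therefore subtract from $F$ its quadratic Taylor polynomial at $\xi/|\xi|$. This gives
$$|(\mathcal T_gF)'''(\xi)|\lesssim\|g\|_\infty\|F\|_{C^{2,\delta}}(1-|\xi|)^{\delta-1},$$
and the Hardy–Littlewood criterion applies. Since $\mathcal T_g((\zeta-1)F)-(\zeta-1)\mathcal T_gF$ is constant, $\mathcal T_g$ commutes with $\mathsf d$. This proves the first bound for all $k$. The second follows from $\mathcal T_gF=\mathcal T_{(1-\zeta)g}(F+\mathsf dF)$.

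(d) Write $\zeta-\bar r=(\zeta-1)+\bar\mu$. For the reverse inequality, apply both bounds of (c) to $F=\mathcal T_{\zeta/\lambda}((\zeta-\bar r)F)$. ∎

## 3. The Stokes problem near a cardioid

The map $w_*=\frac13+\zeta-\frac12\zeta^2$ parametrizes a cardioid with centroid $0$ that contains $\{|z|<5/6\}$. Let $w:\mathbb D\to\Omega$ be a conformal map onto a smooth domain. Set
$$m=w',\qquad\beta=m(1)-m'(1),\qquad\mu=m(1)/\beta,$$
and define $\varepsilon,r,\lambda,\rho$ as above. Then $\beta\lambda$ is the linear Taylor polynomial of $m$ at $1$. In this section we assume
$$0<\varepsilon\le\eta,\qquad|\operatorname{Im}\mu|\le2\varepsilon,\qquad\|w-w_*\|_{2,\varepsilon}\le\eta,\tag{3}$$
where $\eta$ is small. Implicit constants are absolute. From (3),
$$\beta=1+O(\eta),\quad|m-\beta\lambda|\lesssim\eta|\zeta-1|^2,\quad m=\lambda(1+O(\eta)),\quad\|m\|_{1,\varepsilon}\lesssim1.\tag{4}$$

We identify functions on $\Omega$ with their pullbacks. The symbols $\nabla$, $D$ and $\|\cdot\|_s$ refer to $\Omega$; Lebesgue norms on $\mathbb D$ are written out.

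**Lemma 2.** *For $\zeta,\xi\in\mathbb T$,*
$$|w(\zeta)-w(\xi)|\gtrsim|\zeta-\xi|\,\big(\varepsilon+|\zeta-1|^2+|\xi-1|^2\big).$$

*Proof.* By (3),
$$w_\theta=c_1+2c_2\theta+3c_3\theta^2+O(|\theta|^{2+\delta}),\tag{5}$$
with $c_1=i\beta\mu$, $c_2=\frac12\beta(1-2\mu)$ and $c_3=\frac i2+O(\eta)$. For small $\theta,\vartheta$ this gives
$$\operatorname{Im}\frac{w(e^{i\theta})-w(e^{i\vartheta})}{c_2(\theta-\vartheta)}=2\varepsilon+O(\varepsilon^2)+(1+O(\eta))(\theta^2+\theta\vartheta+\vartheta^2)+O\big((|\theta|+|\vartheta|)^{2+\delta}\big).$$
For all other pairs use $C^1$ closeness to $w_*$, whose divided difference $1-(\zeta+\xi)/2$ vanishes only at $\zeta=\xi=1$. ∎

Define the real-linear operators
$$\mathcal FH=mH+\mathcal B(m\bar H),\qquad\mathcal RF=\mathcal B\big(m(F-\bar F)\big)-2P_+(mF).$$
For holomorphic $H$, identity (2) gives $\mathcal B(m\bar H)=(\mathcal T_Hw)'$. This term is Friedrichs' operator [9] in conformal coordinates.

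**Lemma 3.** *Let $(v,q)$ be smooth, with $\operatorname{div}v=0$, $\Delta v-\nabla q=b$ and $(2Dv-qI)n=0$. Put $Q=-q+i\operatorname{curl}v$. Then*
$$2\bar\partial Q=\bar mb,\quad4\partial v=m(Q-\bar Q)\ \text{ in }\mathbb D,\qquad2v_\theta=Qw_\theta\ \text{ on }\mathbb T.\tag{6}$$
*If $2\bar\partial F=\bar mb$, then $H=Q-F$ is holomorphic and $\mathcal FH=\mathcal RF$.*

*Proof.* We have $2v_z=i\operatorname{curl}v$ and $\Delta v-\nabla q=2Q_{\bar z}$. The boundary condition reads $2v_{\bar z}\bar n=qn$. The derivative of $v$ along the tangent $in$ is therefore $in\,v_z-i\bar n\,v_{\bar z}=in\,Q/2$. This proves (6). By (2),
$$\mathcal B(m(Q-\bar Q))=4(P_+v)'=2P_+(mQ).$$
Now substitute $Q=H+F$. ∎

For holomorphic $R$, let $y$ solve $y-\bar y/2=R(0)+R'(0)$, and set $\ell(R)=R(1)+\bar y/2$.

**Lemma 4.** *Let $H$ be holomorphic and smooth up to $\mathbb T$. For $s\in\{2,200,\infty\}$,*
$$\|\lambda H\|_{L^s(\mathbb D)}\lesssim\|\mathcal FH\|_{L^s(\mathbb D)}+|\operatorname{Im}H(0)|.$$
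*Moreover,*
$$|\mu H(1)-\ell(\mathcal FH)|\lesssim\eta\big(|\mu H(1)|+\|\lambda H\|_{L^4(\mathbb D)}\big).$$

*Proof.* Let $\mathcal F_0$ be $\mathcal F$ with $m$ replaced by $\lambda$, and write $H=H_0+H_1\zeta+\cdots$. Then
$$R:=\mathcal F_0H=\lambda H+\bar H_0\lambda-\tfrac r2\bar H_1.$$
Its first two Taylor coefficients satisfy
$$R(0)=2\operatorname{Re}H_0-\tfrac r2\bar H_1,\qquad R'(0)+rR(0)=H_1-\tfrac{r^2}2\bar H_1.$$
Since $r=1+O(\eta)$, these formulas prove both claims for $\mathcal F_0$.

The difference $(\mathcal F-\mathcal F_0)H=(m-\lambda)H+\mathcal B((m-\lambda)\bar H)$ has $L^s$ norm $\lesssim\eta\|\lambda H\|_{L^s}$. For finite $s$ this follows from (4). For $s=\infty$, the second term is $(\mathcal T_H\tilde w)'$, where $\tilde w'=m-\lambda$ and $\|\tilde w\|_{Z^2_1}\lesssim\eta$, so Lemma 1(c) applies. Absorbing the difference proves the first claim.

For the second claim, write $m-\lambda=(\beta-1)\lambda+O(\eta|\zeta-1|^2)$. The Bergman kernel at $1$ is $\pi^{-1}(1-\bar\zeta)^{-2}$. Hence
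$$|\mathcal B((m-\lambda)\bar H)(1)|\lesssim\eta\|H\|_{L^1(\mathbb D)}\lesssim\eta\|\lambda H\|_{L^4(\mathbb D)}.\qquad∎$$

**Korn's inequality.** Put $M(v)=|\int_\Omega v|+|\int_\Omega v\cdot z^\perp|$. Then
$$\|v\|_{H^1(\Omega)}\lesssim\|Dv\|_2+M(v).\tag{7}$$
To see this, subtract from $v$ the Cauchy transform of $v_{\bar z}1_\Omega$, whose gradient has $L^2$ norm $\lesssim\|Dv\|_2$. The remainder is holomorphic, and its $z$-derivative $H$ satisfies $\|\operatorname{Re}H\|_2\lesssim\|Dv\|_2$. Since $\mathcal FH=2\mathcal B(m\operatorname{Re}H)$, Lemma 4 bounds $\|H-i\operatorname{Im}H(0)\|_2$ in the same way. Poincaré's inequality transfers from $\mathbb D$ by conformal invariance, and $M(v)$ controls the remaining rigid motion.

**Local norms.** Fix a small absolute $c>0$. A *patch* is a set $\overline{\mathbb D}\cap B(\zeta_0,c\varepsilon^2/\rho(\zeta_0))$ with $\zeta_0\in\overline{\mathbb D}$. Its image has diameter $\asymp\varepsilon^2$. After rescaling both sets to unit size, $w$ is a uniformly $C^{2,\delta}$ chart, also on the doubled patch.

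Let $|v|_j$ be the supremum over patches of the rescaled $C^{j,\delta}$ norm, and let $|v|_j^{\rm tip}$ be that norm on the patch centred at $1$. Morrey's inequality and the embedding $H^1(\mathbb D)\subset L^{400}(\mathbb D)$ give
$$|v|_0\lesssim\varepsilon\|\nabla v\|_4+\varepsilon^{-\delta}\|v\|_{H^1(\Omega)}.\tag{8}$$

**Lemma 5.** *Let $(v,q)$ be smooth, with $\operatorname{div}v=g$ and*
$$\int_\Omega b\cdot\psi+\int_\Omega(2Dv-qI+G):\nabla\psi=0\quad\text{for all }\psi\in H^1(\Omega),$$
*where $b$ and $G$ are smooth. Put $S=|\nabla v|+|q|$, $N=|\nabla v|_1+|q|_1$, and*
$$\Lambda=\|b\|_2+M(v),\qquad\Gamma=\|G\|_2+\|g\|_2+\varepsilon^2(|G|_1+|g|_1).$$
*Then*
$$\|v\|_2+\|S\|_3\lesssim\Lambda+\varepsilon^{-2/3}\Gamma,\qquad\|S\|_4\lesssim\varepsilon^{-\delta}\Lambda+\varepsilon^{-1}\Gamma,$$
$$N\lesssim\varepsilon^2|b|_0+\varepsilon^{-1}\|S\|_4+\varepsilon^{-2}\Gamma.$$
*If $G=0$ and $g=0$, then also $\|v\|_\infty+\|\rho S\|_{L^{200}(\mathbb D)}\lesssim\Lambda$.*

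*Proof.* Test with $\nabla\Delta^{-1}(q1_\Omega)$, using the whole-plane Laplacian, and then with $v$. By (7),
$$\|v\|_2+\|S\|_2\lesssim\Lambda+\Gamma.$$
The local Schauder estimate for the Stokes system with traction boundary condition [1], rescaled, reads
$$N\lesssim\varepsilon^2|b|_0+|G|_1+|g|_1+\varepsilon^{-2}\sup_\Pi\|S\|_{L^2(w(\Pi))},$$
where $\Pi$ ranges over doubled patches. Hölder's inequality gives the stated bound on $N$.

Suppose next that $G=0$ and $g=0$. Apply Lemma 3 with $F=\mathcal C(\bar mb/2)$. Since $\|F\|_{H^1(\mathbb D)}\lesssim\|b\|_2$, the functions $F$, $F|_{\mathbb T}$ and $\mathcal RF$ are $O(\Lambda)$ in $L^{200}$. The $L^2$ bound gives $|H(0)|\lesssim\Lambda$. Lemma 4 then yields $\|mQ\|_{L^{200}(\mathbb D)}\lesssim\Lambda$.

Now $v=\overline{\mathcal C}\partial v+\overline{P_+\bar v}$, and $2(P_-v)_\theta=P_-(Fw_\theta)$ by (6). Hence $\|v\|_{W^{1,200}(\mathbb D)}\lesssim\Lambda$, which proves the last assertion. Applying Hölder's inequality to $\int_\Omega S^s\asymp\int_{\mathbb D}(\rho S)^s\rho^{2-s}$ gives $\|S\|_3\lesssim\Lambda$ and $\|S\|_4\lesssim\varepsilon^{-\delta}\Lambda$.

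In general, let $b^\flat$ be the $L^2$ projection of $b$ onto rigid motions. Testing with rigid motions gives $\|b^\flat\|_2\lesssim\|G\|_2$. Subtract the solution with force $b-b^\flat$, with $G=0$ and $g=0$, and with the same rigid part as $v$. That solution obeys the bounds just proved. By the first paragraph, the remainder satisfies $\|S\|_2\lesssim\Gamma$ and $\|S\|_\infty\lesssim\varepsilon^{-2}\Gamma$. Interpolation finishes the proof. ∎

## 4. The evolution

Fix $\eta$ small, put $L=\eta^{-2}$, and then take $\kappa>0$ small. Constants in $\lesssim_L$ may depend on $L$. The symbol $o(1)$ refers to $\kappa\to0$, uniformly in time.

Let $\chi_0$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $t_0\in[L,\infty]$ set
$$\chi_1(t)=\chi_0(t/L),\qquad\chi(t)=\chi_1(t)\big(1-\chi_0(L(t-t_0))\big),\qquad f=\kappa\chi(t)\bar z.$$
Solve (1) from rest in the image of
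$$c_0+\zeta-\tfrac12r_0\zeta^2,\qquad r_0=1-L\kappa,\qquad c_0=r_0/(2+r_0^2).$$
Normalize the conformal maps by $w(0,t)=c_0$ and by letting $w(1,t)$ follow a marked boundary particle. Initially $\mu=L\kappa$.

The solution is symmetric about the real axis. Its centroid $Z$ starts at rest at $0$ and solves $\ddot Z=\kappa\chi\bar Z$. Hence
$$\int_\Omega z=\int_\Omega u=0,\qquad\int_\Omega u\cdot z^\perp\ \text{ is a constant of modulus}\le\kappa^2.\tag{9}$$
In this section we use (9) but make no other use of symmetry.

Let $D_t=\partial_t+u\cdot\nabla$, and define
$$a=\operatorname{div}\sigma=D_tu-f,\qquad e=a+\kappa\chi_1\bar z,\qquad A=\kappa\varepsilon^{-4/5}.$$
Write $u_k,p_k,a_k,f_k$ for the $k$-th material derivatives, and put $Q=-p+i\operatorname{curl}u$. The kinematic condition reads
$$w_t=u+Vw_\theta\ \text{ on }\mathbb T,\qquad V\text{ real},\qquad V(1)=0.\tag{10}$$

The bootstrap assumptions are
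$$\begin{gathered}\varepsilon\le2L\kappa,\qquad\|w-w_*\|_{2,\varepsilon}\le\eta,\qquad\|e\|_2\le\eta^{1/2}\kappa,\\ \|a_1\|_2\le\kappa\varepsilon^{-3/4},\qquad\|a_2\|_2\le\kappa\varepsilon^{-2},\qquad|a|_0+|a_1|_0\le\kappa\varepsilon^{-3}.\end{gathered}\tag{11}$$
They hold strictly at $t=0$. Under (11), every positive power of $\varepsilon$ is $o(1)$.

**Proposition 6.** *Suppose that (11), $\varepsilon>0$ and $|\operatorname{Im}\mu|\le2\varepsilon$ hold on $[0,t^*]$, where $t^*\le t_0+8/L$. Then (11) holds there with each right side multiplied by $2/3$. Moreover,*
$$|\dot\mu+\kappa\chi_1/6|\le\kappa/100,\tag{12}$$
$$\|Q-2\dot\mu\zeta/\lambda\|_\infty+\|V\|_{2,\varepsilon}+\|w_t\|_\infty\lesssim A,\qquad\int_0^{t^*}\!A\,dt=o(1),\qquad\|u\|_\infty\lesssim\kappa.\tag{13}$$

The proof has five steps.

### Step 1. Estimates at a fixed time

Differentiate $\int a\cdot\psi+\int\sigma:\nabla\psi=0$ in time, with $D_t\psi=0$. Using $D_t\nabla v=\nabla D_tv-\nabla v\nabla u$, we obtain
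$$\int_\Omega a_k\cdot\psi+\int_\Omega(2Du_k-p_kI+G_k):\nabla\psi=0,\qquad\operatorname{div}u_k=g_k.\tag{14}$$

Give $\nabla u_j$ and $p_j$ weight $j+1$. By induction, $G_k$ is a sum of products of at least two such factors, of total weight $k+1$. The same is true of $g_k$, with no pressure factors. Put $S_k=|\nabla u_k|+|p_k|$ and $Y=S_0^2+S_1$. Then
$$\begin{aligned}|G_1|+|g_1|&\lesssim S_0^2,&|D_tg_1|&\lesssim S_0|\nabla u_1|+S_0^3,\\|G_2|+|g_2|&\lesssim S_0Y,&|D_tg_2|&\lesssim S_0|\nabla u_2|+Y^2,\\|G_3|+|g_3|&\lesssim S_0S_2+Y^2,\quad&|D_tg_3|&\lesssim S_0|\nabla u_3|+YS_2+S_0Y^2.\end{aligned}\tag{15}$$
Differentiating (9) gives $M(u_k)\lesssim\|u\|_2\|u_{k-1}\|_2$ for $1\le k\le3$.

Apply Lemma 5 to (14) successively for $k=0,1,2$. Up to absolute constants, the resulting upper bounds are:

| $k$ | $\Lambda$ | $\Gamma$ | $\Vert u_k\Vert_2+\Vert S_k\Vert_3$ | $\Vert S_k\Vert_4$ | $N_k$ |
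|---|---|---|---|---|---|
| 0 | $\kappa$ | $0$ | $\kappa$ | $\kappa\varepsilon^{-\delta}$ | $\kappa\varepsilon^{-1-\delta}$ |
| 1 | $\kappa\varepsilon^{-3/4}$ | $\kappa^2\varepsilon^{-2\delta}$ | $\kappa\varepsilon^{-3/4}$ | $\kappa\varepsilon^{-1-2\delta}$ | $\kappa\varepsilon^{-2-2\delta}$ |
| 2 | $\kappa\varepsilon^{-2}$ | $\kappa^2\varepsilon^{-1-3\delta}$ | $\kappa\varepsilon^{-2}$ | $\kappa\varepsilon^{-2-3\delta}$ | not needed |

For $k=1$ we used $\Gamma\lesssim\|S_0\|_4^2+\varepsilon^2N_0^2$. Interpolating $S_0$ between $L^4$ and $L^\infty$ shows that $Y$ obeys the same $L^3$ and $L^4$ bounds as $S_1$. For $k=2$ we then used $\Gamma\lesssim\|S_0\|_4\|Y\|_4+\varepsilon^2N_0(N_0^2+N_1)$. The lemma also gives $\|u\|_\infty+\|\rho Q\|_{L^{200}(\mathbb D)}\lesssim\kappa$.

Since $D_t^jz=u_{j-1}$, the table and (8) imply
$$\begin{gathered}\|f_k\|_2+M(u_k)\lesssim_L\kappa+\kappa^2\varepsilon^{1-k}\quad(k=1,2,3),\\|f|_0+|f|_2^{\rm tip}\lesssim\kappa,\qquad|f_1|_0\lesssim_L\kappa\varepsilon^{-1}.\end{gathered}\tag{16}$$
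They also give
$$|u_1|_2\lesssim|u_1|_0+\varepsilon^2N_1\lesssim\kappa\varepsilon^{-3/4-\delta},\qquad|u_2|_0\lesssim\kappa\varepsilon^{-2-\delta}.$$
As $a_k=u_{k+1}-f_k$, the last assumption in (11) is improved.

We also have $|a|_0+|a|_2^{\rm tip}\lesssim\varepsilon^{2\delta}A$. Every patch has radius $\gtrsim\varepsilon^2$, so $\|a\|_{C^\delta(\overline{\mathbb D})}\lesssim A$. We claim that
$$\|\bar ma\|_{0,\varepsilon}\lesssim A.\tag{17}$$

On the rescaled tip patch, $a$ is $O(\varepsilon^\delta A)$ in $C^{2,\delta}$. There, by (4), $\bar m/\varepsilon$ has a bounded expansion of order $2+\delta$ at the tip. So $\bar ma$ has Taylor polynomials $P_k$ of degrees $k=1,2$, whose coefficients of degree $i$ are $O(\varepsilon^{1+\delta-i}A)$.

On annuli of radius $s\le c\varepsilon/4$, the rescaled $C^\delta$ norm of $\bar ma-P_k$ is therefore $O(\varepsilon^{1-k}s^{k+\delta}A)$. On larger annuli, $\bar ma$ and $P_k$ obey this bound separately, because $\bar m$ and $a$ have rescaled norms $O(s)$ and $O(s^\delta A)$. Thus $\|\bar ma\|_{Z^0_k}\lesssim\varepsilon^{1-k}A$, which is (17).

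### Step 2. The boundary velocity

Put
$$F=\mathcal C(\bar ma/2),\quad H=Q-F,\quad J=\overline{\mathcal C}\big(m(F-\bar F)\big),\quad K=\partial_\theta^{-1}(Fw_\theta).$$
By (17) and Lemma 1,
$$\|F\|_{1,\varepsilon}+\|J\|_{2,\varepsilon}+\|K\|_{2,\varepsilon}\lesssim A.$$
The equation $\mathcal FH=\mathcal RF$ reads
$$mH+(\mathcal T_Hw)'=\big(P_+(J-2K)\big)'.$$
Since $|H(0)|\lesssim\kappa$, Lemma 4 gives $\|\lambda H\|_\infty\lesssim A$. Lemma 1(c) then gives $\|\mathcal T_Hw\|_{C^{2,\delta}}\lesssim A$, and hence $\|mH\|_{C^{1,\delta}}\lesssim A$.

Integrating the boundary identity in (6), we find
$$2u=-\mathcal T_Hw+P_+(J-2K)+K+\text{const}\quad\text{on }\mathbb T.\tag{18}$$
The constant is $O(A)$ because $\|u\|_\infty\lesssim\kappa$. In particular, $\|u\|_{C^{2,\delta}(\mathbb T)}\lesssim A$.

*The tangential velocity.* Since $w_t(0)=0$, the quotient $w_t/w_\theta$ extends holomorphically. So (10) gives $P_-V=-P_-(u/w_\theta)$, that is,
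$$\overline{P_-V}=-i\zeta\,\mathcal T_{1/m}P_+\bar u.$$
The function $\psi=-i\bar\zeta\bar F$ on $\mathbb T$ extends holomorphically. By (6), $2\bar u_\theta$ has the same positive frequencies as $\bar m\psi$. Let $\Psi=\partial_\theta^{-1}\psi$, so that $\|\Psi\|_{2,\varepsilon}\lesssim A$. From $\bar m\psi=(\bar m\Psi)_\theta-\bar m_\theta\Psi+\psi(0)\bar m$ we get
$$2P_+\bar u=\mathcal T_m\Psi-\partial_\theta^{-1}\mathcal T_{m_\theta}\Psi+\text{const},$$
again with a constant $O(A)$.

Now apply $\mathcal T_{1/m}$. The first term becomes $\Psi$. For the second, use Lemma 1(b, c) together with $\|m_\theta\|_\infty+\|\rho/m\|_\infty\lesssim1$. Since $V$ is real and $V(1)=0$, we obtain $\|V\|_{2,\varepsilon}\lesssim A$. Hence $\|w_t\|_\infty\lesssim A$.

*The singular part.* Differentiate (10) once and twice at $\zeta=1$, where $V$ vanishes. This gives $|\dot\beta|\lesssim A$ and
$$\dot\beta/\beta+\dot\mu/\mu=Q(1)/2+V_\theta(1).$$
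Therefore
$$2\dot\mu=\mu Q(1)+O(\varepsilon A)=\mu H(1)+O(\varepsilon A).\tag{19}$$

The function $mH$ is Lipschitz with norm $O(A)$, and $|\lambda/m-1/\beta|\lesssim|\zeta-1|$ by (4). Thus $|\lambda H-2\dot\mu\zeta|\lesssim A\rho$, which means that $H-2\dot\mu\zeta/\lambda$ is bounded by $O(A)$. This proves the estimate for $Q$ in (13).

Insert this splitting of $H$ into (18). Lemma 1(c) and the formula $\mathcal T_{\zeta/\lambda}w=(w-w(\bar r))/(\zeta-\bar r)$ give
$$u=-\dot{\bar\mu}\,\frac{w-w(\bar r)}{\zeta-\bar r}+U\ \text{ on }\mathbb T,\qquad\|U\|_{2,\varepsilon}\lesssim A.\tag{20}$$

### Step 3. The closing speed

Let $F_e=\mathcal C(\bar me/2)$. Apply Lemma 3 with the particular solution $F_e-\kappa\chi_1\bar w^2/4$. The corresponding holomorphic function $\hat H$ satisfies $\|\lambda\hat H\|_{L^4(\mathbb D)}\lesssim\kappa$ and
$$\mathcal F\hat H=\mathcal RF_e-\kappa\chi_1\mathcal R(\bar w^2/4).$$

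For the first term, split $m=m(1)+(\zeta-1)\mathsf dm$ in the definition of $\mathcal R$. The constant part contributes $O(\varepsilon\|F_e\|_{C^\delta})=O(\varepsilon A)$ to $\mathcal RF_e(1)$. By the Bergman and Cauchy formulas, the other part contributes
$$O\big(\|F_e\|_{L^4(\mathbb D)}+\|F_e\|_{L^1(\mathbb T)}\big)=O(\|e\|_2).$$
Also $\|\mathcal RF_e\|_{L^2(\mathbb D)}\lesssim\|e\|_2$. Hence $|\ell(\mathcal RF_e)|\lesssim\|e\|_2+\varepsilon A$.

The function $\mathcal R(\bar w^2/4)$ is uniformly within $O(\eta)$ of its value $R_*$ for the cardioid. For the cardioid, $m=1-\zeta$ and $w_*^2=\frac19+\frac23\zeta+\cdots$, so
$$\mathcal B(m\bar w_*^2)=\tfrac m9-\tfrac13,\qquad P_+(m\bar w_*^2)=\tfrac m9-\tfrac23,\qquad R_*=\tfrac14-\tfrac14(1-\zeta)\big(w_*^2+\tfrac19\big).$$
Thus $R_*(1)=\frac14$ and $R_*(0)+R_*'(0)=\frac1{12}$, which gives $\ell(R_*)=\frac13$.

Since $\mu Q(1)=\mu\hat H(1)+O(\varepsilon A)$, Lemma 4 and (19) yield
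$$2\dot\mu=-\tfrac13\kappa\chi_1+O\big(\|e\|_2+\eta\kappa+\varepsilon A\big).$$
This proves (12).

Consequently $\frac45L\kappa\le\varepsilon\le\frac65L\kappa$ for $t\le L$, and
$$-\kappa/5\le\dot\varepsilon\le-\kappa/7\qquad(t\ge L).\tag{21}$$
This improves the first assumption in (11) and gives $t^*\le10L$. For fixed $\gamma\ge0$ it also gives
$$\int_0^t\kappa\varepsilon^{-\gamma}\,dt'\lesssim\begin{cases}(L\kappa)^{1-\gamma},&\gamma<1,\\\varepsilon(t)^{1-\gamma},&\gamma>1.\end{cases}\tag{22}$$
In particular $\int A\,dt=o(1)$, which completes (13).

### Step 4. The shape

The integrating factor is $\zeta-\bar r$, whose time derivative is $\dot{\bar\mu}$. Put $W=(\zeta-\bar r)(w-w(1))$. By (10),
$$W_t-VW_\theta=\dot{\bar\mu}(w-w(1))+(\zeta-\bar r)(u-u(1))-i\zeta V(w-w(1)).$$
When we insert (20), the two terms $\pm\dot{\bar\mu}w$ cancel:
$$W_t-VW_\theta=\dot{\bar\mu}\,(\mathsf dw)(\bar r)\,(\zeta-1)+(\zeta-\bar r)(U-U(1))-i\zeta(\zeta-1)^2\,\mathsf dV\,\mathsf dw.$$
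Each term on the right is $O(A)$ in $Z_2^2$; for the middle term use Lemma 1(d).

Let $W_*=(\zeta-\bar r)(w_*-w_*(1))=-\frac12(\zeta-\bar r)(\zeta-1)^2$. Then $(\partial_t-V\partial_\theta)W_*$ is also $O(A)$ in $Z^2_2$, since $V$ and $\partial_\theta W_*$ both vanish at $1$. Write
$$W-W_*=\beta|\mu|^2(\zeta-1)+(\zeta-1)^2\Phi.$$
By (11) and Lemma 1(d), $\|\Phi\|_{C^{2,\delta}}\lesssim\eta$. Applying $\mathsf d^2$ to the equation for $W-W_*$ gives
$$\Phi_t-V\Phi_\theta=2i\zeta(\mathsf dV)\Phi+i\beta|\mu|^2\mathsf d^2(\zeta V)+O(A)=O(A)\quad\text{in }C^{2,\delta}(\mathbb T).$$

Since $\int\|V\|_{C^{2,\delta}}dt=o(1)$, integration along characteristics yields
$$\|\Phi(t)\|_{C^{2,\delta}}\lesssim L\kappa+\int_0^tA\,dt'=o(1).$$
Lemma 1(d) and $w(0)=\frac13+o(1)$ now give $\|w-w_*\|_{2,\varepsilon}=o(1)$. This improves the second assumption in (11).

### Step 5. Energy estimates

We have $u_1=e-\kappa(\chi_1-\chi)\bar z$ and $\operatorname{div}e=g_1$. Test (14) for $k=1$ with $e$, and move the time derivative off the pressure. With $E_1=\frac12\|e\|_2^2-\int pg_1$,
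$$\dot E_1+2\|De\|_2^2=\kappa\!\int(\dot\chi_1\bar z+\chi_1\bar u)\cdot e+2\kappa(\chi_1-\chi)\!\int D\bar z:De-\!\int pD_tg_1-\!\int G_1:\nabla e.$$

The field $a$ is orthogonal to rigid motions, and $M(\bar z)=O(\eta)$ by closeness to the cardioid. So $M(e)\lesssim\eta\kappa$. Also $|\int pg_1|\lesssim\|S_0\|_3^3\lesssim\kappa^3$. By (7), (15) and Young's inequality, for an absolute $c'>0$,
$$\dot E_1+c'E_1\lesssim\kappa^2\big(\eta^2+L^{-2}+1_{t\ge t_0}\big)+\kappa^3+\kappa^4\varepsilon^{-4\delta}.$$
Since $t\le t_0+8/L$ and $L=\eta^{-2}$, integration gives $\|e\|_2\lesssim\eta\kappa$. This improves the third assumption.

For $k=2,3$, test (14) with $u_k$. With $E_k=\frac12\|u_k\|_2^2-\int p_{k-1}g_k$,
$$\dot E_k+2\|Du_k\|_2^2=\int f_k\cdot u_k-\int p_{k-1}D_tg_k-\int G_k:\nabla u_k.$$
Absorb $\|u_k\|_{H^1}$ using (7), and apply (15), (16) and the table:
$$\dot E_2\lesssim_L\|Y\|_3^3+\kappa^2+\kappa^4\varepsilon^{-2}\lesssim\kappa^2+\kappa^3\varepsilon^{-9/4},$$
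$$\dot E_3\lesssim_L\|Y\|_2\|S_2\|_4^2+\|Y\|_4^4+\kappa^2+\kappa^4\varepsilon^{-4}\lesssim\kappa^2+\kappa^3\varepsilon^{-19/4-6\delta}.$$
The pressure corrections satisfy
$$\Big|\int p_1g_2\Big|\lesssim\|S_0\|_3\|Y\|_3^2\lesssim\kappa^3\varepsilon^{-3/2},$$
$$\Big|\int p_2g_3\Big|\lesssim\|S_0\|_3\|S_2\|_3^2+\|S_2\|_3\|Y\|_3^2\lesssim\kappa^3\varepsilon^{-4}.$$

All the energies vanish at $t=0$. By (22),
$$\|u_2\|_2^2\lesssim_L\kappa^2\varepsilon^{-3/2}\big(\varepsilon^{1/4}+\kappa\big),\qquad\|u_3\|_2^2\lesssim_L\kappa^2\varepsilon^{-4}\big(\varepsilon^{1/4-6\delta}+\kappa\big).$$
Together with (16), these improve the assumptions on $\|a_1\|_2$ and $\|a_2\|_2$. Proposition 6 is proved. ∎

## 5. Proof of Theorem 1

### An unforced solution

For the symmetric solution of Section 4, $\mu$ is real. By Proposition 6, the bounds (11) persist. While $\varepsilon$ stays bounded below, Lemma 2 and Step 1 verify the continuation criterion. So the solution exists until $\varepsilon$ reaches $0$, provided $t\le t_0+8/L$.

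First take $t_0=\infty$. By (21) there is a time, larger than $L$, at which $\varepsilon=\kappa/L$. Now choose this time as $t_0$. By uniqueness the solution is unchanged up to $t_0$. By (21), $\varepsilon$ tends to $0$ at a time
$$T\in[t_0+5/L,\ t_0+7/L],\qquad\text{with }\ \varepsilon\asymp\kappa(T-t).$$
The force vanishes from $t_1=t_0+1/L$ on. The state at $t_1$ is therefore a smooth datum for the unforced problem. We call this solution the *reference solution*.

### The singularity

This part uses only Proposition 6 and $\varepsilon\to0$. Conclusion 1 is already proved, with $\|u\|_\infty\lesssim\kappa$.

The curvature is $\operatorname{Re}(1+\zeta m'/m)/|m|=O(\rho^{-2})$. At $\zeta=1$ we have $m'/m=-r/\mu$, so the curvature there has modulus $\asymp\varepsilon^{-2}$.

By (13), $|Q|\lesssim\kappa/\varepsilon$. At $\theta=\operatorname{Im}\mu-\varepsilon$ we have $\lambda=\varepsilon(1+i)+O(\varepsilon^2)$, and hence
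$$Q=(1-i)\dot\mu/\varepsilon+O(\kappa\varepsilon^{-4/5}).$$
By (12), the real and imaginary parts both have modulus $\asymp\kappa/\varepsilon$. This proves conclusion 2.

By (11) and (13), $w(t)$ converges in $C^2$ to a map $w_T$ with $\|w_T-w_*\|_{Z^2_1}\lesssim\eta$. The estimate $|m|\asymp\rho$, Lemma 2 and (5) pass to the limit with $\mu=0$. Hence $w_T|_{\mathbb T}$ is injective and regular away from $1$, and
$$w_T(e^{i\theta})-w_T(1)=c_2\theta^2+c_3\theta^3+O(|\theta|^{3+\delta}),\qquad\operatorname{Im}(c_3/c_2)>0.$$
Boundary particles move by $\dot\theta=-V$, and this flow is uniformly bi-Lipschitz by (13). This proves conclusion 3.

Finally, (5) gives, locally uniformly in $y$,
$$\frac{w(e^{i\varepsilon y})-w(1)}{\beta\varepsilon^2}=\frac{i\mu}{\varepsilon}\,y+\frac{y^2}2+O(\varepsilon).$$
Since $\operatorname{Re}\mu=\varepsilon$, the main term parametrizes a translate of the parabola $x=y^2/2$. This proves conclusion 4.

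### Stability

Perturb the reference datum at $t_1$, with no symmetry imposed. After a small Galilean transformation, the conservation laws give (9). We no longer know which particle will end at the cusp, so we find it by a shooting argument.

Let $t_2=t_0+2/L$. Label boundary particles by their conformal angle in the reference solution at $t_2$, and mark a particle with label $\vartheta\in[-\vartheta_*,\vartheta_*]$. If $\vartheta_*$ and the perturbation are small, then at $t_2$ the values of $\mu$, $\Phi$, the $E_k$ and all quantities in (11) are as close as we wish to their reference values.

Every estimate in Section 4 is either made at a fixed time or obtained by integrating a differential inequality. Integrate these inequalities along the reference solution on $[0,t_2]$, and along the perturbed solution with its new marking afterwards. The arbitrarily small jump at $t_2$ does not affect the strict improvements. Hence Proposition 6 applies to the perturbed solution as long as $|\operatorname{Im}\mu|\le2\varepsilon$.

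Say that a marking *exits upward* or *downward* if $\mu$ first leaves the cone $|\operatorname{Im}\mu|<\varepsilon$ through $\operatorname{Im}\mu=\varepsilon$ or $\operatorname{Im}\mu=-\varepsilon$, respectively. By (12),
$$\tfrac d{dt}(\pm\operatorname{Im}\mu-\varepsilon)>0.$$
So exits are transversal, and each type persists under small changes of the marking and the datum.

For the reference solution, the marking $\vartheta_*$ must exit. Otherwise the curvature at that particle would blow up as $t\to T$. But in the original normalization its angle stays away from $0$, because the flow of $V$ is bi-Lipschitz, and so its curvature stays bounded. By reflection, the marking $-\vartheta_*$ exits on the opposite side.

The two endpoints therefore exit on opposite sides for all nearby data. For each such datum, the markings that exit upward and those that exit downward form two disjoint, nonempty, relatively open subsets of $[-\vartheta_*,\vartheta_*]$. By connectedness, some marking never exits. For that marking, Proposition 6 holds until $\varepsilon$ reaches zero, and conclusions 1–4 follow as above. ∎

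## 6. Proof of Theorem 2

In the stability argument, add a small stress $\tau_0$ at time $t_1$, with $\|\tau_0\|_{C^2}\le\kappa^2$. Let $X$ be the flow starting at $t_1$. Then $\tau\circ X=\nabla X\tau_0\nabla X^T$. While $\tau$ vanishes near the surface, the system is (1) with $f=\operatorname{div}\tau$. By Piola's identity,
$$f\circ X=\operatorname{div}(\nabla X\,\tau_0),\qquad f_k\circ X=\operatorname{div}\big(\nabla(u_{k-1}\circ X)\,\tau_0\big).\tag{23}$$
This is a Volterra term in the Lagrangian velocity, small on short time intervals. So the local theory of Section 2 applies with the same proof. Since $\tau$ is symmetric, $f$ has zero resultant and zero torque, and (9) still holds.

Add to (11) the assumption $\|X-\mathrm{id}\|_{C^{2,\delta}(|z|\le3/5)}\le1/20$. Then $f$ vanishes near the surface, and $\|f\|_{C^\delta}\lesssim\kappa^2$. This is all that Step 1 requires in order to give the table and the bound $\|a\|_{C^\delta}\lesssim A$.

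Apply interior Stokes estimates to (14) on nested discs with radii between $7/10$ and $4/5$. They give, successively,
$$\|u\|_{H^2}+\|p\|_{H^1}\lesssim\kappa,\qquad\|u\|_{C^{2,\delta}}+\|p\|_{C^{1,\delta}}\lesssim A,$$
$$\|(G_1,g_1)\|_{H^1}\lesssim\kappa A,\qquad\|u_1\|_{H^2}+\|p_1\|_{H^1}\lesssim A,$$
$$\|(G_2,g_2)\|_{H^1}\lesssim A^2,\qquad\|u_2\|_{H^2}\lesssim\kappa\varepsilon^{-2}.$$
By (23),
$$\|f_1\|_2\lesssim\kappa^3,\qquad\|f_1\|_{C^\delta}+\|f_2\|_2\lesssim\kappa^2A,\qquad\|f_3\|_2\lesssim\kappa^3\varepsilon^{-2}.$$
Thus (16) holds.

The force enters the proof in only one other place, the estimate for $E_1$. There we replace $e$ by $e+f=u_1+\kappa\bar z$. This changes $\|e\|_2$ by $O(\kappa^2)$ and adds a source $O(\|f_1\|_2^2)=O(\kappa^6)$, and both changes are negligible.

Finally, $\int A\,dt=o(1)$ improves the assumption on $X$. So Proposition 6 holds, and Section 5 applies unchanged. ∎
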